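# Finite Morse index implies natural energy growth for the Allen–Cahn equation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded entire solution of $\Delta u=u^3-u$ in $\mathbb R^n$, $n\ge4$, with finite Morse index has energy at most $C_nR^{n-1}$ in every ball of radius $R$, where $C_n$ depends only on $n$. Long and Zou proved this growth rate for $4\le n\le9$, with a constant depending on the solution. As a consequence, every monotone solution has natural energy growth, which answers a question of Farina.

## 1. Introduction

Let $u$ be a bounded solution of $\Delta u=u^3-u$ in $\mathbb R^n$, with energy measure
$$\mu=e_u\,dx,\qquad e_u=\tfrac12|\nabla u|^2+\tfrac14(1-u^2)^2 .$$
It has *natural growth* if $\mu(B_R)=O(R^{n-1})$. The best previous results are the following.

- Finite Morse index implies natural growth for $n=2$ (Wang–Wei [WW]) and $n=3$ (Liu–Wang–Wei–Wu [LWWW], Hu [Hu]).
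- Stable solutions are one-dimensional for $n\le7$ (OpenAI [O]).
- For $4\le n\le9$, finite index implies $\mu(B_R(x))\le C_uR^{n-1}$ (Long–Zou [LZ], using the framework of [O]). Combined with [L+], this gives one-dimensionality for $4\le n\le7$.

Long and Zou also show that their radial comparison fails for $n\ge10$, even with ideal constants [LZ, Appendix C]. To our knowledge, natural growth was open for $n\ge10$ even for stable solutions. We remove both the dimension restriction and the dependence on $u$.

**Theorem 1.** *For every $n\ge4$ there is $C_n$ such that every bounded entire solution of finite Morse index satisfies*
$$\mu(B_R(x))\le C_nR^{n-1}\qquad\text{for all }x\in\mathbb R^n,\ R>0 .$$

**Corollary 2.** *(a) In every dimension, bounded stable solutions, and in particular bounded monotone solutions, have natural growth.*

*(b) For $n=10$, every blow-down of a nonconstant bounded finite-index solution is a stable minimal cone of multiplicity one.*

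Part (a) follows from Theorem 1, adding dummy variables if $n\le3$. It answers Open Question 7 of [F] in all dimensions. Part (b) follows from Theorem 1 and [L+, Theorem 1.3], which gives this conclusion for $4\le n\le10$ under natural growth.

**Method.** Sections 3–5 prove an estimate of Schoen–Simon–Yau type [SSY] in all dimensions. The penalized reach, its second variation and the scheme of this estimate come from [O, LZ], and are related to the two-point functions of Andrews and Brendle [A, B]. Our proof avoids the sheeting theorem of [L+], which requires $n\le10$.

The main new step is Section 6. The argument of [O, LZ] follows a single gap between two layers, but in high dimensions the Toda system has stable two-layer solutions. We instead construct a function that *counts* the layers near a given point and is almost subharmonic on the zero set. When the count is large, the interaction between layers is a small error in any dimension.

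## 2. Notation and quoted results

Put $m=n-1$. For $n\le7$, Theorem 1 is contained in [LZ, Corollary B], so we may assume $m\ge5$. We may also assume that $|u|<1$. Since the index is finite, $u$ is stable outside a ball.

Constants $C,c>0$ depend only on $n$ and on parameters fixed in terms of $n$. Constants $C_u$ may also depend on $u$. Set
$$G(t)=\operatorname{sech}^2\tfrac t{\sqrt2},\quad U=\sqrt2\operatorname{artanh}u,\quad q=1-u^2=G(U),\quad p=\nabla U,\quad D=1-|p|^2 .$$
Modica's inequality says $D\ge0$. One computes $\Delta U=-\sqrt2uD$ and
$$\mathcal LD=2|\nabla^2U|^2,\qquad \mathcal L=-\Delta+2\sqrt2\,u\,p\cdot\nabla+2q|p|^2. \tag{2.1}$$

Let $\Sigma=\{u=0\}$, $\Sigma_g=\Sigma\cap\{D<1/4\}$ and $\operatorname{dist}(x)=\operatorname{dist}(x,\Sigma)$. At regular zeros put $\nu=p/|p|$, $A=d\nu$ and $H=\operatorname{tr}A$. For a unit normal $N$, write $A_N=dN$ and $H_N=\operatorname{tr}A_N$. Finally,
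$$K(r)=\sup_xr^{-m}\mu(B_r(x)).$$

Facts (F1)–(F5) are taken from Section 6 of [LZ]. As stated at the beginning of that section, they hold in every dimension. Only (F4) uses stability.

**(F1)** [Lemmas 6.1, 6.4, 6.5.] Either $u$ is a planar transition, and Theorem 1 is clear, or $D>0$, as we now assume. For $k\ge0$,
$$|\nabla^kD|\le C_kD,\qquad |\nabla^{k+2}U|\le C_k\sqrt D.$$
Near each point of $\Sigma_g$, the set $\Sigma$ is a uniformly smooth graph of uniform size. On $\Sigma_g$ we have $H=\partial_\nu D/(2-2D)$ and $|A|^2+|\nabla A|^2+|H|\le CD$. Also
$$\frac d{dr}\big(r^{-m}\mu(B_r)\big)\ge r^{-m}\int_{\partial B_r}(\partial_ru)^2. \tag{2.2}$$
For $r'\ge r\ge1$ we have $K(r)\le Cr$, $K(r')\le CK(r)r'/r$ and $\mathcal H^m(\Sigma_g\cap B_r)\le CK(r)r^m$.

**(F2)** [Lemmas 6.2, 6.3.] For a unit vector $v$, the function $w=q(1-p\cdot v)$ satisfies
$$w=\mathcal K*f_w,\qquad 0\le f_w:=qw+q^2|p-v|^2\le3qw .$$
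Here $\mathcal K$ is the fundamental solution of $-\Delta+2$. It has mass $1/2$, and $\mathcal K(x)\asymp|x|^{-m/2}e^{-\sqrt2|x|}$ for $|x|\ge1$. Its integral over a hyperplane at distance $t$ from the origin is $e^{-\sqrt2t}/(2\sqrt2)$.

**(F3)** [Lemma 6.6.] Let $u_j$ be solutions with $u_j(0)=0$, $\nu_j(0)=v=e_n$ and $\varepsilon_j=D_j(0)\to0$. Along a subsequence, locally smoothly,
$$U_j\to x_n,\qquad (p_j-e_n)/\sqrt{\varepsilon_j}\to V,\qquad w_j/\varepsilon_j\to W\ge0.$$
Here $V$ is the gradient of a harmonic function of $x'=(x_1,\dots,x_m)$, $V(0)=0$ and $W(0)=1/2$. Moreover,
$$(-\Delta+2-G(x_n))W=G(x_n)^2|V|^2,\qquad H_j(0)/\varepsilon_j\to\partial_nW(0).$$

**(F4)** [Equation (6.3), Lemma 6.8 and Proposition 6.10, after cutting off the unstable ball.] Let $\varepsilon_0=1/(100m)$. For small $\delta>0$ there is a function $S\asymp D$ on $\Sigma\cap\{D<\delta\}$, namely $(|A|^2+I_P)/2$ in [LZ], such that $(1-\varepsilon_0)|A|^2\le S$, $|H|\le0.72\,S$, and
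$$(1-\varepsilon_0)\int_\Sigma S\psi^2\le\int_\Sigma|\nabla\psi|^2+C_u\sup\psi^2 \tag{2.3}$$
for Lipschitz $\psi$ compactly supported in $\Sigma\cap\{D<\delta\}$. For compactly supported Lipschitz $\eta$ on $\mathbb R^n$,
$$\int q^3D\eta^2\le2\int q^2|\nabla\eta|^2+C_u\sup\eta^2. \tag{2.4}$$
Both inequalities extend by truncation to the decaying test functions used below.

**(F5)** [Proposition 6.9, Lemma 6.11.] For $L\ge1$ there is $\delta_L>0$ such that, at zeros with $D(z)<\delta_L$, the set $\Sigma\cap B_{8L}(z)$ is one graph of small slope and
$$|\nabla H(z)|^2\le CL^{-m-2}\int_{\Sigma\cap B_{2L}(z)}D^2.$$
Every hypersurface satisfies $|\nabla A|^2\ge(1+\frac1m)|\nabla|A||^2-C|\nabla H|^2$.

We use two further theorems, both valid in all dimensions. Put $\sigma_0=2\sqrt2/3$, and let $\omega_m$ be the volume of the unit $m$-ball.

**(HT)** [HT, Theorem 1.] Blow-downs with locally bounded energy subconverge to $\sigma_0$ times the weight of a stationary integral varifold.

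**(W)** [W, Theorem 9.1.] There are $\tau,\alpha\in(0,1)$ with the following property. If $u(z)=0$, $r\ge C$ and $\mu(B_r(z))\le(1+\tau)\sigma_0\omega_mr^m$, then in $B_{cr}(z)$ the set $\Sigma$ is the graph of a function $f$ with $|\nabla f|+r^\alpha[\nabla f]_{C^\alpha}\le C$.

## 3. Three local lemmas

Sections 3 and 4 do not use stability.

**Lemma 3.1.** *If $u>0$ in a ball $B_r$ with $r\ge C$, then $U(x)\ge(1-C/r)\operatorname{dist}(x,\partial B_r)$ at points of $B_r$ where this distance is at most $r/2$. Everywhere,*
$$\operatorname{dist}-C\sqrt{\operatorname{dist}}\le|U|\le\operatorname{dist}.$$
*In particular $e^{-\sqrt2\operatorname{dist}}\le q\le Ce^{-\operatorname{dist}}$.*

*Proof.* Center the ball at $0$ and fix $L$ large. Put
$$\sigma=(|x|^2+Lr)^{1/2},\qquad \varrho=(r^2+Lr)^{1/2}-\sigma,\qquad \underline U=\varrho-\tfrac Lr(1-e^{-\varrho}),$$
and $\underline u=\tanh(\underline U/\sqrt2)$. For large $r$, in $B_r$,
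$$\Delta\underline U+\sqrt2\,\underline u\,(1-|\nabla\underline U|^2)\ge\frac Lre^{-\varrho}|\nabla\varrho|^2+\frac{L\underline u}{\sqrt2\,\sigma}-\frac n\sigma>0 .$$
Indeed, the first term exceeds $n/\sigma$ when $\varrho\le1$, and the second does when $\varrho\ge1$. Thus $\underline u$ is a subsolution vanishing on $\partial B_r$.

By approximation we may assume $u>0$ on $\overline B_r$. At a maximum of $\underline u/u$, the equations give $\underline u^2\le u^2$. Hence $U\ge\underline U$, which yields both lower bounds. The upper bound follows from $|p|\le1$. ∎

**Lemma 3.2.** *Suppose that a zero-free ball of radius $r\ge C$ touches $\Sigma$ at $y$, with inner normal $N$. Then $D(y)\le C/r$, and $H_N(y)\le o(1/r)$ uniformly as $r\to\infty$.*

*Proof.* Assume $u>0$ in the ball. Lemma 3.1 gives $p(y)\cdot N\ge1-C/r$, so $D(y)\le C/r$.

Suppose $H_j\ge c/r_j$ along a sequence with $r_j\to\infty$. Then $\varepsilon_j\asymp1/r_j$, and we apply (F3). By Lemma 3.1, the harmonic limit of $(U_j-x_n)/\sqrt{\varepsilon_j}$ is nonnegative. It vanishes at $0$, so $V=0$. Lemma 3.1 also gives $\int_0^sW(0,t)G(t)^{-1}dt\le Cs$. Hence
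$$\liminf_{t\to+\infty}W(0,t)/G(t)<\infty .$$

By Choquet's theorem, $W$ is an average of extremal positive solutions of $(-\Delta+2-G)h=0$. By Harnack's inequality, each horizontal translate of such an $h$ is bounded by a multiple of $h$, and hence is proportional to $h$. So $h=e^{b\cdot x'}f(x_n)$ with $f''=(2-|b|^2-G)f$.

If $b\ne0$, positivity forces $f'/f\ge-(2-|b|^2)_+^{1/2}$, so $f/G\to\infty$ at $+\infty$. If $b=0$ and $f'(0)\ge0$, convexity gives the same conclusion. By Fatou's lemma, almost every $h$ in the average therefore has $f'(0)<0$. This contradicts $\partial_nW(0)>0$. ∎

**Lemma 3.3.** *Let $w$ be as in (F2). If $\operatorname{dist}(x)\ge\kappa|x-z|$ with $\kappa>0$, then $w(x)\le C_\kappa e^{\sqrt2|x-z|}w(z)$.*

*Proof.* Since $|\Delta w|\le2w$, Harnack's inequality gives $w(y)\le Ce^{C|x-y|}w(x)$ for all $x,y$. So we may assume that $t=|x-z|$ is large.

For small $\kappa'>0$, on $B_{\kappa't}(x)$ we have
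$$f_w\le Ce^{-\kappa t/2+C\kappa't}w(x)\le w(x).$$
Outside this ball, $\mathcal K(x-y)\le C_\kappa e^{\sqrt2t}\mathcal K(z-y)$. Hence $w(x)\le\frac12w(x)+C_\kappa e^{\sqrt2t}w(z)$. ∎

## 4. The penalized reach

Fix a small $\delta_1>0$. Choose a smooth function $\Gamma$ on $(0,1]$ and $\delta_2\in(0,\delta_1)$ such that:

- $\Gamma(s)=1/s$ for $s\le1-\delta_1$;
- $\Gamma$ equals a constant $\Gamma_1$ for $s\ge1-\delta_2$;
- $-s^{-2}\le\Gamma'\le0$ and $(1-s^2)|\Gamma''|\le0.01$ for $s\ge1-\delta_1$.

For example, take $\Gamma'=-s^{-2}\chi\big(L^{-1}\log\frac{\delta_1}{1-s}\big)$ with a cutoff $\chi$ and $L$ large. Then $1\le s\Gamma(s)\le\Gamma_1$ and $\Gamma_1>1$. Following [O, LZ], define
$$d(z)=\inf_{y\in\Sigma\setminus\{z\}}|y-z|\;\Gamma\Big(\frac{|\nu(z)\cdot(y-z)|}{|y-z|}\Big),\qquad E=e^{-\sqrt2\,d/\Gamma_1},$$
with $d=0$ at singular zeros. We record the basic properties.

**Tubes.** The principal curvatures at $z$ are at most $2/d$ in absolute value, and
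$$|\nu(z)\cdot(y-z)|\le\Gamma_1|y-z|^2/d(z)\qquad(y\in\Sigma). \tag{4.1}$$
So for $|t|<d(z)/(2\Gamma_1)$, the point $z$ is the unique nearest zero to $z+t\nu(z)$. On this range the normal map is injective, and $I+tA$ and its inverse are bounded. Lemma 3.2 gives $D\le C/d$, so $d<\infty$. Conversely, $D\to0$ forces $d\to\infty$, by (F1).

**Contacts.** A zero $y$ attaining the infimum is a *contact*. If there is none, some principal curvature equals $\pm2/d$.

A contact lies on the boundary of the zero-free region
$$\mathcal O_z=\{z+te:\ |e|=1,\ N\cdot e>0,\ 0<t\,\Gamma(N\cdot e)<d(z)\},\qquad N=\pm\nu(z).$$
This region is a dilate of a fixed smooth domain. Let $N_y$ be its inner normal at $y$. For large $d(z)$, Lemma 3.2 gives
$$D(y)\le C/d(z),\qquad H_{N_y}(y)\le o(1/d(z)). \tag{4.2}$$

**Regularity.** On $\Sigma_g$, the function $d$ is locally semiconcave and $|\nabla d|\le C(1+d)^2$. This is the purely geometric Theorem 7.8 of [LZ], and it holds for every $m$. Indeed, $d$ is locally an infimum of functions bounded in $C^2$: for long chords one fixes $y$, and for short chords one fixes the displacement in a graph chart.

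### 4.1. Isolation at the scale of the reach

**Lemma 4.1.** *If $d=d(z)\ge C$, then in $B_{cd}(z)$ the set $\Sigma$ is one graph of slope at most $1/10$. On it, $|\nabla^jH|\le d^{-j-3/2}$ for $j=0,1,2$.*

*Proof. Step 1: density.* We claim that the hypothesis of (W) holds with $r=cd$. Otherwise there are solutions and zeros with $d_j\to\infty$, and radii $r_j=o(d_j)$ at which that hypothesis holds with equality. Since $D(z_j)\to0$, we have $r_j\to\infty$.

Rescale $B_{r_j}(z_j)$ to $B_1$, with $\nu=e_n$, and let $\mu_j$ be the rescaled energy. By (4.1) and Lemma 3.1, $\mu_j\to0$ locally off $\{x_n=0\}$. We bound $\mu_j(B_2)$ by a convexity argument in the spirit of [Wh]; see also [CM].

Let $\Phi=|x|^{-m}-3^{-m}+Lx_n^2$. Its horizontal Laplacian on $\{x_n=0\}$ is $2m|x|^{-m-2}$. So for $L$ large and $\eta$ small, the $m$ smallest eigenvalues of $\nabla^2\Phi$ have sum at least $c$ on $\{\frac12\le|x|\le4,\ |x_n|\le\eta\}$. Also $\Phi<0$ on the part of this set where $|x|=4$.

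The tensor $e_uI-\nabla u\otimes\nabla u$ is divergence free, and $|\nabla u|^2\le e_u$. Test it with $\Phi_+\nabla\Phi$, cut off in $B_1\setminus B_{1/2}$ and in $\{\eta/2<|x_n|<\eta\}$. This gives
$$\mu_j(B_2)\le C\mu_j(B_1)+o(1).$$
By (HT) and the constancy theorem, the limit in $B_2$ is an integer multiple of the plane. Its density ratio in $B_1$ is $1+\tau$, a contradiction.

Thus (W) applies. After rotating and decreasing $c$, we obtain the asserted graph.

*Step 2: a maximum principle.* Write $F\prec d^{-\gamma}$ if, for some $c>0$ and every $\varepsilon>0$,
$$|F|\le C_\varepsilon d^{\varepsilon-\gamma}\quad\text{on }B_{cd}(z)\cap\{\operatorname{dist}<c\log^2d\}.$$
If all derivatives of $F$ are bounded, interpolation on unit balls gives the same estimate for each derivative.

Apply Lemma 3.1 to balls of radius $d^{\alpha/3}$ tangent to the graph and then shifted away from it by $Cd^{-\alpha/3}$. These are zero-free by (W). On each unit ball, $U$ therefore differs by $\prec d^{-\alpha/3}$ from an affine function with unit gradient. Hence $\nabla^2U\prec d^{-\alpha/3}$ and $p_n\ge1/2$ in this region.

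For bounded $F$ we have
$$\mathcal LF\prec d^{-\gamma}\ \Longrightarrow\ F\prec d^{-\gamma}. \tag{4.3}$$
Indeed, $\mathcal L(1-\log q)\ge|p|^2$ and $\mathcal L(q^{-1})\ge|p|^2q^{-1}$. On a ball $B_{c\log^2d}(x_0)$, compare $\pm F$ with
$$C_\varepsilon d^{\varepsilon-\gamma}(1-\log q)+Cq^{-1}\exp\big(\eta\sqrt{1+|x-x_0|^2}-\eta c\log^2d\big),$$
where $\eta$ is small. This proves (4.3) at points with $\operatorname{dist}(x_0)\le\frac12\eta c\log^2d$.

*Step 3: tangential derivatives.* Use coordinates $(x',t)$ with $t=U$, and write $x_n=f(x',t)$. Let $\partial$ denote $x'$-derivatives at fixed $t$, and put $\xi=\partial f$. Then
$$\xi_t=\partial\sqrt{(1+|\xi|^2)/(1-D)}. \tag{4.4}$$
The coefficients of $\mathcal L$ are uniformly smooth functions of $(t,\xi,D)$. The Hessian $\nabla^2U$ is linear in $(\partial\xi,\partial D,D_t)$, and $H$ is linear in $(\partial D,D_t)$, with coefficients of the same kind.

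Suppose $\nabla^2U\prec d^{-\gamma}$. Then (2.1) and (4.3) give $D\prec d^{-2\gamma}$, and hence $H\prec d^{-2\gamma}$. Apply interior $W^{2,r}$ estimates at scale $d$ to the mean curvature equation for $f(\cdot,0)$. Taking $r$ arbitrarily large and interpolating gives $\partial\xi\prec d^{-\min(1,2\gamma)}$ at $t=0$. Integration along the characteristics of (4.4) extends this bound to $|t|\le c\log^2d$. So $\nabla^2U\prec d^{-\min(1,2\gamma)}$.

After finitely many iterations we obtain the case $k=0$ of
$$\partial^j\xi\prec d^{-j}\quad(j\le k+1),\qquad \partial^jD\prec d^{-2-j}\quad(j\le k).$$
Assume this for some $k$. By interpolation, $\partial^{k+1}H\prec d^{-2-k}$. The same $W^{2,r}$ argument, applied to the equation differentiated $k+1$ times, gives $\partial^{k+2}\xi\prec d^{-2-k}$ at $t=0$.

Differentiating (4.4) gives a linear transport equation for $\partial^{k+2}\xi$. Its zeroth-order coefficient is $\prec d^{-1}$ and its source is $\prec d^{-2-k}$. So the bound holds for $|t|\le c\log^2d$.

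Finally, applying $\partial^{k+1}$ to (2.1) gives $\mathcal L\partial^{k+1}D\prec d^{-3-k}$, and (4.3) closes the induction. The case $k=2$ proves the lemma. ∎

### 4.2. Comparison of $D$ and $E$

**Lemma 4.2.** *There is $C_0\ge1$ with $E\le C_0D$ on $\Sigma$. For $z\in\Sigma_g$ put $\tau(z)=\frac1{2\sqrt2}\log\frac1{C_0D(z)}$. Then $\tau\le d/(2\Gamma_1)$, and*
$$q(z+t\nu)\le Ce^{-\sqrt2|t|}\qquad\text{for }|t|\le\tau(z).$$

*Proof.* Take $v=\nu(z)$ in (F2), so that $w(z)\le D(z)$. For the first claim we may assume that $d$ is large. Fix a small $\kappa>0$.

Suppose there is no contact, or there is one at distance less than $\kappa d$. Then Lemma 4.1 and Taylor's formula give $|A|\ge1/d$ somewhere in $B_{2\kappa d}(z)$. By (F1), $D(z)\ge cd^{-2}e^{-C\kappa d}\ge cE$.

Otherwise let $y=z+\ell e$ be a contact with $|e|=1$ and $\ell\ge\kappa d$. Then $s=|e\cdot\nu|\ge\kappa$. For $0<t\le(1-s/4)\ell$, the point $x=z+te$ lies in $\mathcal O_z$ and satisfies $ct\le\operatorname{dist}(x)\le\ell-t$. Lemmas 3.1 and 3.3 give
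$$1-p(x)\cdot\nu=w(x)/q(x)\le Ce^{\sqrt2\ell}D(z).$$
If the right side were at most $s^2/8$, we would have $|p\cdot e|\ge s/2$ along this segment. Then $|U|\ge3s\ell/8$ at its endpoint, which is at distance $s\ell/4$ from $y$. This is impossible, so $D(z)\ge ce^{-\sqrt2\ell}\ge cE$.

For $|t|\le d/(2\Gamma_1)$, the same two lemmas give $1-p(z+t\nu)\cdot\nu\le Ce^{2\sqrt2|t|}D(z)$. Integrating yields $|U(z+t\nu)|\ge|t|-C$ for $|t|\le\tau(z)$. ∎

**Lemma 4.3.** *There are $\lambda,\delta_0>0$ with the following property. If $z\in\Sigma$, $D(z)\le\delta_0$, and $D(y)\le e^{\lambda|y-z|}D(z)$ for all $y\in\Sigma$, then*
$$D(z)^2\le C\int_{\Sigma_g\cap B_1(z)}(|A|^4+E^2).$$

*Proof.* Fix $k$ large, and then $\lambda\le1/(4k)$ small. Suppose the claim fails along a sequence with $z=0$, $\nu=e_n$ and $\varepsilon=D(0)\to0$. In (F3) we then have $\nabla V=0$ on the unit disc, so $V\equiv0$. Also $E(z')=o(\varepsilon)$ at some $z'\in\Sigma\cap B_1$.

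Put $P=\log(1/\varepsilon)$. Every zero in $B_{2kP}$ has $D\le\sqrt\varepsilon$. Hence it has $|A|\le C\varepsilon^{1/4}$ and, by Lemma 4.2, $d\ge cP$. So each zero $y\in B_{2P}$ is the center of a sheet that is $C^1$-close, with error $o(1)$, to a flat disc of radius $kP$. This sheet contains $\Sigma\cap B_{cP}(y)$.

Let $\Sigma_0$ be the sheet through $0$. Boundedly many other sheets cover the rest of $\Sigma\cap B_{2P}$. They do not cross $\Sigma_0$, so they make an angle $O(1/k)$ with it. For large $k$, the shortest chord from $z'$ to each of them therefore has $\Gamma=\Gamma_1$, and so has length at least $d(z')/\Gamma_1$.

Evaluate $w=\mathcal K*f_w$ at a fixed point, and split the integral into three parts.

- The exterior of $B_P$ contributes $o(\varepsilon)$.
- Points of $B_P$ whose nearest zero is not on $\Sigma_0$ contribute at most $CE(z')=o(\varepsilon)$. This follows from $f_w\le Ce^{-2\operatorname{dist}}$ and the hyperplane integrals of $\mathcal K$.
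- Let $x\in B_P$ have nearest zero $y\in\Sigma_0$. By (F1), $w(y)\le D(y)+|\nu(y)-e_n|^2\le C\varepsilon e^{2\lambda|y|}$. Lemma 3.3 then gives $w(x)\le C\varepsilon e^{\sqrt2|x_n|+2\lambda|x'|}$. Also $f_w(x)\le Ce^{-|x_n|}w(x)$.

For small $\lambda$, dominated convergence yields $W=\mathcal K*(GW)$ and $GW\le Ce^{2\lambda|x'|}$. Thus $M=\sup e^{-2\lambda|x'|}W$ is finite, and
$$M\le M\int\mathcal Ke^{2\lambda|x'|}\le\tfrac34M.$$
This contradicts $W(0)=1/2$. ∎

### 4.3. The differential inequality

Call a contact $y$ of $z$ a *plateau contact* if $|\nu\cdot(y-z)|\ge(1-\delta_2)|y-z|$. Where one exists, select one measurably, call it $y(z)$, and set $H^*(z)=(H_{N_y}(y))_+$. Elsewhere set $H^*=0$.

**Proposition 4.4.** *There is $c_*>0$ such that, weakly on $\{d>C\}\subset\Sigma$,*
$$\Delta\log d\le1.1\,|A|^2\mathbf 1_{\{d|A|\ge c_*\}}+\frac{\Gamma_1}d\big(|H|+H^*\big).$$
*On $\{d>C,\ H^*>0\}$, the map $z\mapsto y(z)$ is injective, $d(y)\le d(z)$, and $\int\Phi(y(z))\,dS_z\le1.01\int_{\Sigma_g}\Phi$ for every $\Phi\ge0$.*

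*Proof.* By semiconcavity, it suffices to work at points where $d$ is twice differentiable. Let $y=z+\ell e$ be a contact. Write $e=sN+tv$ with $s=\cos\alpha>0$, $t=\sin\alpha$ and $v$ a unit tangent vector. Compute $A$ and $H$ with respect to $N$.

The $y$-gradient of $\ell\Gamma(s)$ is $Z=(\Gamma-s\Gamma')e+\Gamma'N$, so $N_y=-Z/|Z|$. The vector $Z$ makes the angle $\alpha+\beta$ with $N$, where $\tan\beta=-t\Gamma'/\Gamma$ and $0\le\beta\le\alpha$.

Take an orthonormal frame $v_1=v,\dots,v_m$ at $z$. Rotate it by $\alpha+\beta$ in the plane of $N$ and $v$ to obtain a frame at $y$. Move $z$ and $y$ along the corresponding geodesics. With $w=y-z$, the second derivative of $\ell\Gamma(s)$ is
$$Z\cdot\ddot w+\Gamma'w\cdot\ddot N+(\Gamma-s\Gamma')\ell^{-1}|\dot w\wedge e|^2+2\Gamma'\dot w\cdot\dot N+\ell\Gamma''\dot s^2 .$$
Here $\dot w=0$ except in the first direction. Put $k=\cos\beta-\cos\alpha\in[0,t^2]$ and $k'=1-\cos(\alpha+\beta)\in[0,2t^2]$. The first variation and the sum of the second variations give
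$$\nabla d=-t\big((\Gamma-s\Gamma')v-\ell\Gamma'Av\big),$$
$$\Delta d\le\mathcal T-\ell s\Gamma'|A|^2+(\Gamma-s\Gamma')\frac{k^2}\ell-2k'\Gamma'A(v,v)+\ell t^2\Gamma''\Big|Av-\frac k\ell v\Big|^2,$$
where
$$\mathcal T=|Z|H_{N_y}(y)+(Z\cdot N)H+\Gamma'w\cdot\nabla H.$$
Set $J=\Delta d-|\nabla d|^2/d=d\,\Delta\log d$.

*Case $s\ge1-\delta_2$.* Here $|\nabla d|^2/d=\Gamma_1t^2/\ell\ge\Gamma_1k^2/\ell$. So $J\le\Gamma_1(|H|+H^*)$.

*Case $s\le1-\delta_1$.* Here $k=0$, $k'=2t^2$ and $\ell=sd$. Therefore
$$J\le\mathcal T+d|A|^2-\frac{t^2}{s^2d}\big(4-d^2|Av|^2\big),\qquad d|Av|\le2 .$$

*Case $1-\delta_1<s<1-\delta_2$.* Young's inequality gives $\Delta d\le\mathcal T+1.04\,d|A|^2+Ct^4/d$, with $C$ independent of $\delta_1$. If $d|A|\le1/2$, then $|\nabla d|\ge t$.

For small $\delta_1$, the last two cases both give
$$J\le\mathcal T+1.05\,d|A|^2-\frac{\delta_2}{2d}\mathbf 1_{\{d|A|\le1/2\}}.$$
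It remains to show that $\mathcal T\le o(1/d)$ in these cases. If $\ell\ge cd$, then $s\ge c$, and this follows from (4.2) and Lemma 4.1. If $\ell<cd$, then $y$ lies on the graph of Lemma 4.1, and
$$\mathcal T=s^{-2}\big(H(y)-H(z)-w\cdot\nabla H(z)\big)+2H(z)=O(d^{-3/2}).$$
The claimed inequality follows, with $c_*^2=\delta_2/5$.

*No contact.* Choose $N$ so that $B=-A_N$ has the eigenvalue $\lambda=2/d$, with unit eigenvector $v$. Along the geodesic in direction $v$, with arclength $r$,
$$\lambda\ge\frac{2N\cdot(y-z)}{|y-z|^2}=\lambda+\frac r3\nabla B(v,v,v)+O(r^2).$$
Hence $\nabla B(v,v,v)=0$, so $a=\nabla B(v,v,\cdot)$ is orthogonal to $v$.

Extend $v$ to a unit field such that, at $z$, $\nabla_vv=a/(2\lambda)$ and the derivatives in directions orthogonal to $v$ vanish. Put $f=B(v,v)$. Then $\nabla f=a$, and the Codazzi equations give
$$\Delta f\ge(\Delta B)(v,v)+|a|^2/\lambda.$$
The function $2/f$ touches $d$ from above. Simons' identity therefore gives $J\le d|A|^2+2|H|+d^2|\nabla^2H|$. This suffices, by Lemma 4.1 and $d|A|\ge2$.

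*The map $z\mapsto y$.* At a plateau contact, $z=y+\ell N_y$, so $d(y)\le\Gamma_1\ell=d(z)$. The condition $H_{N_y}>0$ determines $N_y$, and $z$ is the first zero on that ray. This gives injectivity.

The area elements satisfy $s\,dS_z=\det(I+\ell A_{N_y})\,dS_y$. The matrix here is nonnegative, because $y$ locally minimizes the distance from $z$. So its determinant is at most $(1+\ell H_{N_y}/m)^m=1+o(1)$, by (4.2). ∎

## 5. An $L^2$ estimate for $D$ in all dimensions

For a large $d_*$, fixed below, let $\Sigma_*=\{d>2d_*\}$ and $\Sigma_b=\Sigma\setminus\Sigma_*$.

**Theorem 5.1.** *For every ball $B_R$ with $R\ge C$,*
$$\int_{\Sigma_g\cap B_R}(D^2+|\nabla A|^2)+\big|B_R\cap\{\operatorname{dist}(\cdot,\Sigma_b)<1\}\big|\le CK(R)R^{m-4}+C_u .$$

*Proof.* Let $x_0$ be the center and $\omega=e^{-|x-x_0|/R}$. Define the finite quantities
$$\mathcal A=\int_{\Sigma_g}(|A|^4+|\nabla A|^2)\omega,\qquad\mathcal D=\int_{\Sigma_g}D^2\omega,\qquad\mathcal B=\int_{\{\operatorname{dist}(\cdot,\Sigma_b)<1\}}\omega\,dx,$$
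$$\mathcal V=R^{-2}\int_{\Sigma_g}D\omega+R^{-4}\int_{\Sigma_g}\omega+C_u .$$
Note that $\int_{\Sigma_g\cap\Sigma_b}\omega\le C\mathcal B$. Let $\chi=\chi(d)$ be a cutoff equal to $0$ for $d\le d_*$ and to $1$ for $d\ge2d_*$. The radius $R$ is taken large after all other parameters are fixed.

*Step 1: curvature.* Given $z\in\Sigma_g$, let $z^*$ maximize $e^{-\lambda|y-z|}D(y)$ over $y\in\Sigma$. Then $D(z)\le e^{-\lambda|z-z^*|}D(z^*)$. For large $d_*$, either $z^*\in\Sigma_b$ or Lemma 4.3 applies at $z^*$. Integrating in $z$ gives
$$\mathcal D\le C_1\Big(\mathcal A+\int_{\Sigma_*}E^2\omega+\mathcal B\Big),$$
with $C_1$ independent of $d_*$.

Let $\eta=\chi\sqrt\omega$. Multiply Simons' identity
$$\tfrac12\Delta|A|^2=|\nabla A|^2+A:\nabla^2H+H\operatorname{tr}A^3-|A|^4$$
by $\eta^2$, and integrate by parts using $\operatorname{div}A=\nabla H$. Combine the result with (2.3) for $\psi=|A|\eta$ and with the Kato inequality in (F5). Since $\varepsilon_0\ll1/m$, absorption gives
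$$\int(|A|^4+|\nabla A|^2)\eta^2\le C\int|A|^2|\nabla\eta|^2+C\int(|\nabla H|^2+H^4)\eta^2+C_u .$$
If $D<\delta\le\delta_L$ on $\{d\ge d_*\}$, then (F5) bounds the last integral by $C(L^{-2}+\delta^2)\mathcal D$.

Fix $L$, then $\delta$, then $d_*$, so that $\mathcal A\le\mathcal D/(2C_1)+C(\mathcal B+\mathcal V)$. We also take $d_*\ge1000$ and above the threshold of Proposition 4.4. Then
$$\mathcal A+\mathcal D\le C\Big(\int_{\Sigma_*}E^2\omega+\mathcal B+\mathcal V\Big). \tag{5.1}$$

*Step 2: the integrated reach inequality.* Let $Q\ge0$ be Lipschitz, nonincreasing and exponentially decaying on $[d_*,\infty)$. Test Proposition 4.4 with $\chi Q(d)\omega$.

Where $d(z)\le\sqrt R$, move the $H^*$ term to $y(z)$. This is possible because $\omega(z)\le1.01\,\omega(y)$ there and $Q(t)/t$ is nonincreasing. We obtain
$$\begin{aligned}\int_{\Sigma_*}\frac{-Q'}d|\nabla d|^2\omega\le{}&\int_{\Sigma_*}\Big(1.1\,Q|A|^2\mathbf 1_{\{d|A|\ge c_*\}}+2.1\,\Gamma_1\frac Qd|H|+\frac{Q|\nabla d|}{Rd}\Big)\omega\\&+CQ(d_*)\mathcal B+Q(\sqrt R)\int_{\Sigma_g}\omega .\end{aligned} \tag{5.2}$$

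*Step 3: the bad set.* Put $\Sigma_{\le T}=\Sigma\cap\{d\le T\}$ and
$$M(T)=\mathcal B+\int_{\Sigma_*\cap\Sigma_{\le T}}D\omega.$$
We show that for every $\varepsilon>0$ there is $T$ such that, for large $R$,
$$\mathcal B\le\varepsilon M(T)+C_u. \tag{5.3}$$

Fix a large $T$ and let $\psi=\min\{1,\log_+(T^2/d)/\log T\}$. Apply (5.2) with $Q=\log_+(T^2/t)$, using $D\ge c_T$ on $\Sigma_{\le T^2}$. For large $R$ this gives
$$\int_{\Sigma_*}|\nabla\psi|^2\omega\le CM(T^2)/\log T. \tag{5.4}$$

Take $L\gg T^2$. By (F1) and $cE\le D\le C/d$, there is $T'\ge T^2$ such that all zeros within distance $4L$ of $\Sigma_{\le T^2}$ have $d\le T'$. The unit ball around each $z\in\Sigma_{\le T^2}$ contributes at least $c_T\omega(z)$ to $M(T')$. Hence
$$\int_{\{\operatorname{dist}(\cdot,\Sigma_{\le T^2})\le2L\}}\omega\,dx\le C_TL^nM(T'). \tag{5.5}$$

Let $\zeta=\min\{1,(2-\operatorname{dist}(\cdot,\Sigma_{\le T})/L)_+\}$. On the tube
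$$\Omega=\{z+t\nu(z):d(z)>T,\ |t|<\tau(z)\}$$
put $\beta=\min\{1,\tau(z)-|t|\}$, and put $\beta=0$ elsewhere. Define
$$\eta=\beta\,\psi(z)+(1-\beta)\zeta .$$
This function is Lipschitz, because $\psi=\zeta=1$ on the part of $\partial\Omega$ where $d(z)=T$. For large $T$, it equals $1$ within distance $1$ of $\Sigma_b$. So (2.4) gives
$$c\mathcal B\le\int q^2|\nabla\eta|^2\omega+R^{-2}\int q^2\eta^2\omega+C_u .$$

By (5.5), the second term on the right is at most $M(T')/\log T$ for large $R$. The first term has three parts.

- The part containing $\nabla\psi$ is bounded by a multiple of (5.4).
- The part containing $\nabla\beta$ is supported where $\tau-1\le|t|\le\tau$ and $T<d(z)\le T'$. There $|\nabla\beta|\le C$, and $q^2\le CD(z)$ by Lemma 4.2. It contributes at most $C(M(T')-M(T))$.
- The part containing $\nabla\zeta$ carries the factor $L^{-2}$. Where $\operatorname{dist}\ge n\log L$, we have $q^2\le CL^{-2n}$ and use (5.5). At the other points, a nearest zero $z$ has $T<d(z)\le T'$, and $\operatorname{dist}\ge\tau(z)-1$. Lemma 3.1 then gives $q^2\le Ce^{C\sqrt{\log L}}D(z)$, and the normal map has Jacobian at most $C\log^mL$. For large $L$, the total contribution is at most $M(T')/\log T$.

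Thus, with $C$ independent of $T$,
$$\mathcal B\le CM(T')/\log T+C\big(M(T')-M(T)\big)+C_u .$$
Average this over $T_0<T_1<\dots<T_{J-1}$, where $T_{j+1}=T_j'$. The middle terms telescope. Taking $T_0$ and $J$ large proves (5.3), with $T=T_J$.

*Step 4: interaction.* Fix $\varepsilon$ and a large $T$ satisfying (5.3). Put $\lambda_0=1/(\sqrt2\,\Gamma_1)$, so that $E=e^{-2\lambda_0d}$. Define $f$ by $f(1)=1$ and
$$-\frac{tf'}f=\frac1{\log T}\ \text{ on }[1,T],\qquad \frac85\ \text{ on }[T,T_2],\qquad\lambda_0t\ \text{ on }[T_2,\infty).$$
Then $f\ge1/e$ on $[1,T]$ and $f(d)^2\ge E$. Moreover $f(d)^2\asymp f'(d)^2\asymp E$, with constants depending on $f$.

Let $Q(t)=\int_t^\infty rf'(r)^2dr$ and $\bar t=\max(t,T_2)$. Then
$$Q\le\tfrac45f^2+\big(\tfrac12\lambda_0\bar t+\tfrac14\big)f(\bar t)^2 .$$
On $[T,T_2]$, $f^2$ is a multiple of $t^{-16/5}$, and $16/5>3$. We can therefore choose $T_1\gg T$, and then $T_2\gg T_1$, so that
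$$Q\le0.81f^2\quad(t\le T_1),\qquad t^2Q\le\varepsilon\ \text{ and }\ \frac Qt\le\Big(\frac{\lambda_0}2+\frac2t\Big)f^2\quad(t\ge T_1).$$
By (F4), in both ranges the first two terms of the integrand in (5.2) have sum at most $0.92\,Sf^2+C\varepsilon|A|^4$. Young's inequality for the third term gives
$$0.99\int_{\Sigma_*}f'^2|\nabla d|^2\omega\le0.92\int_{\Sigma_*}Sf^2\omega+C(\mathcal B+\varepsilon\mathcal A)+C_f\mathcal V .$$
On the other hand, (2.3) with $\psi=\chi f(d)\sqrt\omega$ gives
$$0.99\int_{\Sigma_*}Sf^2\omega\le1.01\int_{\Sigma_*}f'^2|\nabla d|^2\omega+C\mathcal B+C_f\mathcal V .$$
Since $1.01\cdot0.92<0.99^2$, the integral $\mathcal Y=\int_{\Sigma_*}Df^2\omega$ satisfies
$$\mathcal Y\le C(\mathcal B+\varepsilon\mathcal A)+C_f\mathcal V,$$
with $C$ independent of $\varepsilon$ and $f$.

*Step 5: conclusion.* We have $M(T)\le\mathcal B+e^2\mathcal Y$ and $\int_{\Sigma_*}E^2\omega\le C_0\mathcal Y$. For small $\varepsilon$, (5.1), (5.3) and Step 4 give $\mathcal A+\mathcal D+\mathcal B\le C\mathcal V$. Absorb $R^{-2}\int D\omega$ by Young's inequality, and use $\int_{\Sigma_g}\omega\le CK(R)R^m$. ∎

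## 6. Counting layers: proof of Theorem 1

Since $K$ is nondecreasing, it suffices to bound $K=K(R)$ for all $R$ that are large in terms of $u$. We may assume that $K$ exceeds a large dimensional constant. Choose $x_0$ with $\mu(B_R(x_0))\ge KR^m/2$. Balls without a specified center are centered at $x_0$. Put
$$\ell=R/\sqrt K\in[c\sqrt R,R],\qquad\rho=(R^2+|x-x_0|^2)^{1/2},\qquad\mathfrak e=D^2+|\nabla A|^2\ge c|A|^4 .$$
Since $m\ge5$, the constant $C_u$ in Theorem 5.1 can be absorbed:
$$\int_{\Sigma_g\cap B_r}\mathfrak e\le CK\,\frac rR\,r^{m-4}\qquad(r\ge R). \tag{6.1}$$

### 6.1. The counting function

Fix a small dimensional constant $\alpha>0$. Fix a Lipschitz cutoff $\theta$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Consider points $x,y\in\Sigma_g$, a unit normal $N$ at $y$, a number $t>0$ and a vector $h\in\mathbb R^n$ with $|h|<\alpha$, such that
$$x=y+t(N+h).$$
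Subscripts indicate the point of evaluation. Put $L=\ell+t$, $s=\sqrt{t/\ell}$, $F=(1+s)^{-8n}$, and
$$\zeta=\Big[\theta\Big(\frac{L|A_y|}\alpha\Big)\,\theta\Big(\frac{|\nu_x\wedge N|}\alpha\Big)\,\theta\Big(\frac{D_x}\delta\Big)\,\theta\Big(\frac{D_y}\delta\Big)\Big]^4 .$$
Call $(x,y,N,t,h)$ a *link* if $\zeta>0$. The chord of a link is almost normal at both ends. So by Lemma 4.2,
$$t\asymp|x-y|,\qquad t\ge c\,d(y)\ge c\log(1/D_y). \tag{6.2}$$

For fixed $h$, the differential of $(y,t)\mapsto y+t(N+h)$ is within $O(\alpha)$ of an isometry. Thus $y$ and $t$ are locally smooth functions of $x\in\Sigma$, and $x\mapsto y$ is locally bi-Lipschitz with uniform constants. All derivatives below are taken along $\Sigma$ in $x$, with $h$ fixed.

Let $\langle\cdot\rangle(x)$ denote the sum over the links with given $x$ and $h$, averaged over $|h|<\alpha$. The counting function is
$$\Theta=\langle\zeta F\rangle .$$

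The average over $h$ serves to control multiplicities. For fixed $x$, the map $(y,t)\mapsto h=(x-y)/t-N$ has Jacobian $\asymp t^{-n}$. So $\langle\cdot\rangle$ is integration against a measure comparable to $t^{-n}\,dt\,dS_y$.

On a ball of fixed size about the endpoint $y$ of a link, the radial derivative of $u$ with respect to $x$ satisfies $|\partial_ru|\ge c$. Hence (2.2) gives, for $r\ge1$,
$$\langle\mathbf 1_{\{t\le r\}}\rangle\le C\int_{B_{3r}(x)}\frac{(\partial_ru)^2}{|x-x'|^m}\,dx'\le CK(r). \tag{6.3}$$
The same argument bounds the corresponding average over links with given $y$.

Thus all the sums below converge, $\Theta\le CK$, and $\Theta$ is Lipschitz. It vanishes where $D\ge3\delta/4$.

**Lemma 6.1.** $\displaystyle\int_{\Sigma_g\cap B_{3R}}\Theta\ge cK^{3/2}R^m$.

*Proof.* Since $e_u\le Ce^{-2\operatorname{dist}}$, the set $\{\operatorname{dist}<1\}\cap B_{2R}$ has volume at least $cKR^m$. By Theorem 5.1, the part near $\Sigma_b$ is negligible. So $\Sigma_g\cap B_{3R}$ has area at least $cKR^m$.

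By (6.1), the points with $D\ge\delta/2$ or $|A|\ge\alpha/(6\ell)$ have area at most $C\ell^4KR^{m-4}=CR^m/K$. Among the other points there is a set $\Sigma'$, of area $\asymp KR^m$, whose normals lie within $\alpha/10$ of one unit vector $e_0$.

Let $e$ be a unit vector within $\alpha/10$ of $e_0$. Cut the lines parallel to $e$ into segments of length $\ell$. The segments meeting $B_{3R}$ form a set of $m$-dimensional measure at most $CR^{m+1}/\ell$. Let $k$ be the number of points of $\Sigma'$ on a segment. Then $\int k\asymp KR^m$, and Cauchy–Schwarz gives
$$\int k(k-1)\ge cK^2R^{m-1}\ell-CKR^m\ge cK^{3/2}R^m .$$
Integrating over $e$ yields
$$\iint|x-y|^{-m}\,dS_x\,dS_y\ge cK^{3/2}R^m,$$
where the integral runs over pairs in $\Sigma'$ with $|x-y|\le\ell$ and chord direction within $\alpha/10$ of $\pm e_0$. For such a pair, every $t$ with $\big||x-y|/t-1\big|\le\alpha/10$ defines a link with $\zeta=1$ and $F\ge c$. ∎

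### 6.2. Almost subharmonicity

Write $\nabla\Theta=X+Y$, where $X=\langle\zeta\nabla F\rangle$ and $Y=\langle F\nabla\zeta\rangle$. Put
$$\gamma=\frac{|\nabla s|}{1+s},\qquad\delta_\rho=(\ell\log\rho)^{-1/2},$$
$$\mathcal G=\langle\zeta F\gamma^2\rangle,\qquad\mathcal I=\delta_\rho\langle\zeta F(D_x+D_y)\rangle,\qquad\mathcal E=\ell^2\Big(\frac\rho R\Big)^{1/4}\big\langle\sqrt F\,(\mathfrak e_x+\mathfrak e_y)\big\rangle .$$
We have $|\nabla t|/(4L)\le\gamma\le C$ and $|\nabla F|\le CF\gamma$. Hence $\mathcal G\le C\Theta$ and $|X|^2\le C\Theta\mathcal G$.

**Lemma 6.2.** *For $0<\sigma\le1$,*
$$\frac{|Y|}\ell+\frac{|Y|^2}\Theta+\Big\langle F\frac{|\nabla\zeta|^2}\zeta\Big\rangle\le\sigma\mathcal G+C\sigma^{-3}\mathcal E. \tag{6.4}$$
*Moreover,*
$$\operatorname{div}X\ge\tfrac12\mathcal G-C\mathcal I-C\mathcal E, \tag{6.5}$$
$$\int_{\Sigma_g}(\rho/R)^{5/2-m}\,\mathcal E\le CKR^{m-2}. \tag{6.6}$$

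*Proof.* Differentiating the cutoff gives
$$|\nabla\zeta|\le C\zeta^{3/4}\Big[(L|\nabla A_y|+|A_y|)\mathbf 1_{\{L|A_y|\ge c\}}+\mathbf 1_{\{D_x+D_y\ge c\}}+(|A_x|+|A_y|)\mathbf 1_{\{L\gamma\ge c\}}\Big].$$
We estimate the first two terms directly by $\mathfrak e$, and apply Young's inequality to the third. This gives
$$\frac{|\nabla\zeta|}L+\frac{|\nabla\zeta|^2}\zeta\le\sigma\zeta\gamma^2+C\sigma^{-3}L^2(\mathfrak e_x+\mathfrak e_y).$$
Replace $\sigma$ by $c\sigma\ell/L$, and use $F(L/\ell)^6\le\sqrt F$ and $|Y|^2\le\Theta\langle F|\nabla\zeta|^2/\zeta\rangle$. This proves (6.4).

For (6.5), let $b$ be the distance to the piece of $\Sigma$ near $y$, so that $t=b(x-th)$. The Hessian of $b$ is $B=A_N(I+tA_N)^{-1}$, extended by zero in the direction $N$. Differentiating twice in an orthonormal frame $e_i$ at $x$ gives
$$(1+h\cdot N)\Delta t=\sum_iB(e_i-t_ih,\,e_i-t_ih)-H_x\,\nu_x\cdot N .$$
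Since $|\nu_x\wedge N|\asymp|\nabla t|\le C\alpha$, the sum is at most $\operatorname{tr}B+C\alpha|A_y||\nabla t|$. Also $\operatorname{tr}B\le|H_y|-\frac12t|A_y|^2$. For small $\alpha$ we obtain
$$\Delta t\le C(D_x+D_y)+\frac{|\nabla t|^2}{2t},\qquad\text{hence}\qquad\Delta s\le C\,\frac{D_x+D_y}{\sqrt{t\ell}} .$$
It follows that
$$\Delta F\ge F\gamma^2-CF\,\frac{D_x+D_y}{\sqrt{t\ell}}.$$

If $D_x+D_y\le\rho^{-1/4}$, then $t\ge c\log\rho$ by (6.2), and the last term contributes at most $C\mathcal I$. Otherwise it is at most $CF\rho^{1/4}(D_x+D_y)^2$, which contributes at most $C\mathcal E$. The remaining term $\langle\nabla\zeta\cdot\nabla F\rangle$ is controlled by Young's inequality and (6.4). This proves (6.5).

For (6.6), let $w=(\rho/R)^{11/4-m}$. Then $w_x\le C(L/\ell)^mw_y$ and $\sqrt F\le(\ell/L)^{2n}$. Use (6.3) at $x$ for the term $\mathfrak e_x$, and at $y$ for the term $\mathfrak e_y$. Together with (6.1), this bounds the left side of (6.6) by
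$$C\ell^2K\int_{\Sigma_g}w\,\mathfrak e\le C\ell^2K^2R^{m-4}\sum_{j\ge0}2^{-j/4}=CKR^{m-2}.\qquad∎$$

The next lemma says that at the scale $R'=e^\ell$, the count is bounded up to the error $\mathcal E$.

**Lemma 6.3.** *There is a dimensional constant $\Lambda_0$ with $\Theta\le\Lambda_0+R'^2\mathcal E$.*

*Proof.* Links with $D_y\ge1/R'$ contribute at most $R'^2\mathcal E$. By (6.2), the other links have $d(y)\ge c\ell$ and $t\ge c\ell$. The normal tubes are disjoint, so for $r\ge c\ell$ the set $\{d\ge c\ell\}\cap B_r(x)$ has area at most $Cr^n/\ell$. These links therefore contribute at most $C\sum_{j\ge0}2^j2^{-4nj}$. ∎

### 6.3. A convex function of the count

Let $\varepsilon>0$ be a small dimensional constant, fixed below, and put $\Lambda=2\Lambda_0e^{1+4/\varepsilon}$. Define $\phi=\phi(\Theta)\ge0$ and $\Psi=\Psi(\Theta)$ by
$$\log_+\frac\Lambda\Theta=1-e^{-\phi/4}+\frac1\varepsilon\sqrt{\frac\phi\ell},\qquad\Psi'=e^{-\phi},\qquad\Psi(0)=0 .$$
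Then $\Psi$ is convex, $\sqrt{\Psi'}$ is Lipschitz, and $\Theta-\Lambda\le\Psi\le\Theta\Psi'\le\Theta$. The quantity $\mathcal N=\Theta\Psi''/\Psi'=-d\phi/d\log\Theta$ satisfies
$$0\le\mathcal N\le\min\big\{4e^{\phi/4},\ 2\varepsilon\sqrt{\ell\phi}\,\big\}.$$
For large $R$, the following statements hold with $C$ independent of $\varepsilon$.

**(a)** $(1+\mathcal N)^4\Psi'\le C$.

**(b)** Where $\phi\le10\log\rho$, we have $\delta_\rho\mathcal N\le C\varepsilon$ and $\delta_\rho\Theta\Psi'\le C\varepsilon\Psi$. For the second bound, note that $\phi$ increases by at most $C$ when $\log\Theta$ decreases by $\delta_\rho/\varepsilon\le1$.

**(c)** Where $\phi\ge10\log\rho$, we have $\Theta\le\Lambda$ and $(1+\mathcal N^2)\Psi'\le C\rho^{-8}$.

**(d)** $R'^{-2}\Theta\Psi'\le2\mathcal E+CR'^{-12}$. Indeed, if $\Theta\le2\Lambda_0$, then $\phi\ge16\ell$. Otherwise Lemma 6.3 applies.

### 6.4. Conclusion

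All integrals below are over $\Sigma_g$. Let
$$\varphi=(\rho/R)^{5/2-m}e^{-\rho/R'}.$$
For $\beta=m-\frac52$ we have $-\Delta\rho^{-\beta}\ge\beta\rho^{-\beta-2}(\frac12-\rho|H|)$ on $\Sigma_g$. By Young's inequality,
$$-\Delta\varphi\ge\big(c\rho^{-2}-CR'^{-2}-CH^2\big)\varphi,\qquad|\nabla\varphi|\le C(\rho^{-1}+R'^{-1})\varphi\le C\varphi/\ell .$$

Integrating by parts twice gives
$$\int\Psi\,(-\Delta\varphi)+\int\varphi\big(\Psi'\operatorname{div}X+\Psi''X\cdot\nabla\Theta\big)=\int\Psi'\,Y\cdot\nabla\varphi .$$
Here $2X\cdot\nabla\Theta\ge|\nabla\Theta|^2-|Y|^2$. By (6.4) with $\sigma=1/(8+8\mathcal N)$, and by (a),
$$\Psi''|Y|^2=\mathcal N\Psi'|Y|^2/\Theta\le\tfrac18\Psi'\mathcal G+C\mathcal E .$$
Also $H^2\Psi\le CD^2\Theta\le C\mathcal E$. Using (6.5), and (6.4) for the right side, we obtain
$$\mathcal P:=\int\varphi\big(\rho^{-2}\Psi+\Psi'\mathcal G+\Psi''|\nabla\Theta|^2\big)\le C\int\varphi\big(\Psi'\mathcal I+\mathcal E+R'^{-2}\Theta\Psi'\big). \tag{6.7}$$

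We estimate the interaction term $\mathcal I$ by stability. On links, put
$$\psi^2=(\delta_\rho\varphi\Psi')(x)\,\zeta F.$$
Apply (2.3) to the function $\langle\psi^2\rangle^{1/2}$ of $x$. Apply it also to the analogous function of $y$, obtained by averaging over the links with given $y$. By (6.3), the squares of both functions are at most $CK$. By Cauchy–Schwarz and the bi-Lipschitz correspondence between $x$ and $y$, both have Dirichlet energy at most $C\int\langle|\nabla\psi|^2\rangle$. Hence
$$\int\varphi\Psi'\mathcal I\le C\int\delta_\rho\varphi\Big[(\rho^{-2}+R'^{-2})\Theta\Psi'+\mathcal N\Psi''|\nabla\Theta|^2+\Psi'(\mathcal G+\mathcal E)\Big]+C_uK .$$

Consider the terms $\rho^{-2}\Theta\Psi'$ and $\mathcal N\Psi''|\nabla\Theta|^2$. Where $\phi\le10\log\rho$, they contribute at most $C\varepsilon\mathcal P$, by (b). Elsewhere they are at most $C\rho^{-8}(\Lambda+\mathcal E)$, by (c) and $|\nabla\Theta|^2\le C\Theta(\mathcal G+\mathcal E)$. The term $\Psi'\mathcal G$ contributes at most $C\ell^{-1/2}\mathcal P$.

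The constants here are independent of $\varepsilon$, and $\mathcal P$ is finite. We now fix $\varepsilon$ so small that these multiples of $\mathcal P$ are absorbed in (6.7). This also fixes $\Lambda$ in terms of $n$. By (d), (6.6) and the area bound in (F1),
$$\mathcal P\le C\int\varphi\big(\mathcal E+\rho^{-8}+R'^{-12}\big)+C_uK\le CKR^{m-2}$$
once $R$ is large in terms of $u$.

On $B_{3R}$ we have $\varphi\rho^{-2}\ge cR^{-2}$. Since $\Theta\le\Psi+\Lambda$, it follows that
$$\int_{\Sigma_g\cap B_{3R}}\Theta\le CKR^m .$$
Comparison with Lemma 6.1 gives $K^{1/2}\le C$, where $C$ depends only on $n$. This proves Theorem 1. ∎
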